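\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\d}{\mathrm{d}}

\title{Optical molecular imaging in an unknown medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the inverse source problem for the radiative transfer equation when the medium is unknown too. In dimensions $n\ge3$, under a convexity condition on the rays, we prove that generically a single boundary measurement determines the source, the absorption, the scattering coefficient, the anisotropy factor and the refractive index, with H\"older stability. The uniqueness is global and no coefficient is assumed small. If there is no incoming light, the medium has to be known in an arbitrarily thin layer under the surface of the body.
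\end{abstract}

\maketitle

\section{Introduction}

Optical molecular imaging locates light emitting markers inside a living body from the light that reaches its surface. On its way out, that light is absorbed, refracted, and scattered many times. The existing uniqueness theorems take the optical properties of the tissue as given. In practice those properties vary from one subject to another, and they have to be guessed or measured by a second modality. Algorithms that fit the medium and the source to the same data have therefore been developed in the diffusion approximation, see \cite{HKCW}, \cite{Be}. We prove that in the transport model, such a simultaneous recovery is generically possible. The model is the following.

Let $\Omega\subset\R^n$, $n\ge3$, be a smooth, bounded, strictly convex domain, and let the body occupy a domain $\Omega_0\Subset\Omega$. Denote by $\partial_\pm S\Omega$ the set of $(x,\theta)\in\partial\Omega\times S^{n-1}$ with $\theta$ pointing outwards, respectively inwards. The light field $u(x,\theta)$ solves
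\begin{equation}\label{rte}
\theta\cdot\nabla_xu+\nabla\lambda\cdot\nabla_\theta u+\sigma u-\int_{S^{n-1}}k(x,\theta\cdot\theta')u(x,\theta')\,\d\theta'=f(x),\qquad u|_{\partial_-S\Omega}=h.
\end{equation}
Here $e^{\lambda(x)}$ is the \textit{refractive index}, $\sigma(x)$ is the total \textit{absorption}, $\nabla_\theta$ is the gradient on the sphere, and $u$ is the radiance divided by $e^{(n-1)\lambda}$, see \cite{B}. The \textit{collision kernel} has the form
\[
k(x,t)=\sigma_s(x)\,p(g(x),t),
\]
with a scattering coefficient $\sigma_s$ and an anisotropy parameter $g$ that both depend on $x$. The main example is the Henyey--Greenstein phase function \cite{HG}, the standard model for tissue,
\begin{equation}\label{hg}
p(g,t)=|S^{n-1}|^{-1}(1-g^2)(1+g^2-2gt)^{-n/2},\qquad 0<g<1.
\end{equation}
The measurement is the single function $u|_{\partial_+S\Omega}$. In molecular imaging $h=0$, but we allow incoming light as well.

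Section~\ref{sec_2} deals with the direct problem. The regularity that we need is in Theorem~\ref{thm_direct}.

Section~\ref{sec_3} deals with the recovery of $(f,\sigma,k,\lambda)$ from the measurement. Under an explicit non-degeneracy condition on $u$, we prove global uniqueness, uniqueness from partial data, and stability, see Theorem~\ref{thm_main}. That condition holds on an open and dense set, see Theorem~\ref{thm_gen}. In particular, for \emph{every} medium satisfying the convexity condition, a generic unknown source reveals both itself and the medium, if the latter is known in a thin layer under the surface of the body. With one generic illumination $h$, no such layer is needed, and the source can be arbitrary too.

For a known medium, uniqueness for $f$ was proved by Bal and Tamasan \cite{BT} for weakly anisotropic scattering, and by Stefanov and Uhlmann \cite{SU} for an open and dense set of $(\sigma,k)$. For kernels of finite degree on surfaces, see \cite{BM}. The medium itself can be found from infinitely many illuminations \cite{CS}, and the absorption from one time dependent measurement \cite{A}. When $k=\lambda=0$, our problem is the identification problem of SPECT, see \cite{So}, \cite{HR} for special classes of $\sigma$. The closest work there is that of Stefanov \cite{St}, who proved local uniqueness and stability in the plane near generic $(\sigma,f)$ under a non-trapping condition, and non-uniqueness for radial pairs. Stefanov, Uhlmann and Vasy \cite{SUV} recovered $\lambda$ from the full lens data under a convexity condition like ours. We are not aware of an earlier uniqueness theorem for a source together with an unknown multiply scattering medium.

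As in the Bukhgeim--Klibanov method \cite{BK} and in \cite{SUV}, we view the difference of two media as a source, which has the form $\sum c_i(x)R_i(x,\theta)$. One scalar equation then has to determine many functions $c_i$, seven of them for $n=3$ and \eqref{hg}. The local method of Uhlmann and Vasy \cite{UV}, \cite{V} and its matrix version \cite{PSUZ} use rays almost tangent to a convex hypersurface. If $n=3$, only two tangent directions are normal to a given tangential covector, which is too few for ellipticity. We obtain the missing equations by applying powers of a covariant form of John's ultrahyperbolic operator \cite{J} before backprojecting. This leads to the Carleman estimate of Section~\ref{sec_4}.

\section{The Direct Problem}\label{sec_2}

We assume that $g$ takes values in a compact convex set $\mathcal P\subset\R^d$, that $p$ is positive and real analytic on $\mathcal P\times[-1,1]$, and that $\int p(g,\theta\cdot\theta')\,\d\theta'=1$. Write $K$ for the integral operator in \eqref{rte}, and
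\[
T_0=\theta\cdot\nabla_x+\nabla\lambda\cdot\nabla_\theta,\qquad T_1=T_0+\sigma,\qquad T=T_1-K.
\]
The integral curves of $T_0$ project to the \textit{rays} $\gamma_{x,\theta}(t)$. These are the geodesics of $e^{2\lambda}\d x^2$, parameterized by Euclidean length.

A \textit{configuration} is a collection $\m=(\lambda,\sigma,\sigma_s,g,f,h)$ with the following properties. The functions $\lambda,\sigma,\sigma_s,f\in C^\infty(\R^n)$ are real and supported in $\bar\Omega_0$, with $0\le\sigma_s\le\sigma$, and $g\in C^\infty(\bar\Omega;\mathcal P)$. The illumination $h$ is a smooth real function on the manifold of oriented lines. Every ray leaves $\bar\Omega$, an open condition on $\lambda$. We use the topology of $C^\infty$ convergence on compact sets.

\begin{theorem}\label{thm_direct}
For any configuration $\m$,

(a) problem \eqref{rte} has a unique bounded solution $u$. It belongs to $C^\infty(\bar\Omega\times S^{n-1})$ and depends continuously on $\m$.

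(b) The solution $T^{-1}F$ of $Tu=F(x,\theta)$, $u|_{\partial_-S\Omega}=0$, satisfies $\|T^{-1}F\|_{C^N}\le C_N\|F\|_{C^N}$ for all $N$ and all $F$ supported over $\bar\Omega_0$.
\end{theorem}

\begin{proof}
Let $L$ exceed the lengths of all rays in $\bar\Omega$. A ray that has left $\bar\Omega$ does not return. For $F$ supported over $\bar\Omega_0$, we therefore have, with $\gamma=\gamma_{x,\theta}$,
\[
T_1^{-1}F(x,\theta)=\int_{-L}^0\exp\Big(-\int_t^0\sigma(\gamma(r))\,\d r\Big)F(\gamma(t),\dot\gamma(t))\,\d t,
\]
and this operator is bounded in each $C^N$. The solution $u_b$ of \eqref{rte} with $k=0$, called the ballistic part, is smooth by the same integration. Equation \eqref{rte} means that $u=u_b+Qu$, where $Q=T_1^{-1}K$. Since $\sigma_s\le\sigma$, the norm of $Q$ in $L^\infty$ is at most $1-e^{-L\max\sigma}$. The unique bounded solution is thus
\begin{equation}\label{neumann}
u=\sum_{j\ge0}Q^ju_b.
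\end{equation}

\begin{lemma}\label{lem_Q}
(a) The measure of $\{(t,\theta)\in[-L,0]\times S^{n-1};\ \gamma_{x,\theta}(t)\in A\}$ tends to $0$ with the measure of $A\subset\R^n$, uniformly in $x\in\bar\Omega$.

(b) For $N\ge1$, with $C$ locally uniform in $\m$,
\[
\|Q^2F\|_{C^N}\le\tfrac12\|F\|_{C^N}+C\|F\|_{C^{N-1}}.
\]
\end{lemma}

\begin{proof}
Let $J(x,t,\theta)$ be the Jacobian of $(t,\theta)\mapsto\gamma_{x,\theta}(t)$. For fixed $(x,\theta)$, it vanishes only at $t=0$ and at finitely many conjugate points. The measure of $\{(t,\theta);\ |J|\le\eps\}$ is upper semicontinuous in $(x,\lambda)$ and decreases to $0$ with $\eps$. It is therefore uniformly small for small $\eps$, all $x$, and all nearby $\lambda$. On $\{|J|\ge\eps\}$ the map has bounded multiplicity, and (a) follows by a change of variables.

Differentiate $KT_1^{-1}KF$ up to $N$ times. The terms not bounded by $C\|F\|_{C^{N-1}}$ have the form
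\[
\int b(x,\theta,t,\theta',\theta'')\,(\partial_y^\alpha F)(\gamma_{x,\theta'}(t),\theta'')\,\d t\,\d\theta'\,\d\theta'',\qquad|\alpha|=N,
\]
with $b$ smooth and vanishing near $t=-L$. Split the integral by a smooth cutoff in $J/\eps$. The part where $|J|\le2\eps$ is bounded by a small multiple of $\|F\|_{C^N}$. Where $|J|\ge\eps$, the derivative $\partial_y$ is a smooth vector field in $(t,\theta')$, and one integration by parts gives the bound $C_\eps\|F\|_{C^{N-1}}$. This proves (b).
\end{proof}

By part (b) of the lemma and induction on $N$, the series \eqref{neumann} converges absolutely in each $C^N$, with bounds locally uniform in $\m$. This gives the smoothness of $u$ and statement (b). Continuity in $\m$ follows from those bounds, the Arzel\`a--Ascoli theorem, and uniqueness.
\end{proof}

\section{The Inverse Problem}\label{sec_3}

Let $\mathcal M$ be the set of configurations for which there is $\varphi\in C^\infty(\bar\Omega)$ with
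\begin{equation}\label{convex}
T_0\varphi(x,\theta)=0\quad\Longrightarrow\quad T_0^2\varphi(x,\theta)>0,\qquad(x,\theta)\in\bar\Omega\times S^{n-1}.
\end{equation}
This is an open condition on $\lambda$. It holds with $\varphi=|x|^2$ whenever $x\cdot\nabla\lambda>-1$, in particular when there is no refraction.

For $g,g'\in\mathcal P$, set
\[
p_0(t)=p(g,t),\qquad p_i(t)=\int_0^1\partial_{g_i}p(g+r(g'-g),t)\,\d r,\quad i=1,\dots,d,
\]
so that $p(g',\cdot)=p_0+\sum(g_i'-g_i)p_i$. We assume from now on that for all $g,g'$,
\begin{equation}\label{poly}
\text{no nontrivial linear combination of $p_0,\dots,p_d$ is a polynomial.}
\end{equation}
This holds for \eqref{hg} with $\mathcal P$ any compact interval in $(0,1)$. Indeed, $p(g,t)$ continues analytically in $t$ until it blows up at $(1+g^2)/2g$. That point is strictly monotone in $g$, and $\partial_gp$ blows up there faster than $p$. Let $P_i$ be the operator with kernel $p_i(\theta\cdot\theta')$, where $g=g(x)$.

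Let $R=(R_1,\dots,R_m)$ be smooth functions on $S^{n-1}$, extended to $v\in\R^n\setminus0$ as homogeneous of degree $0$. We call them \textit{independent on complex lines} if for all $\theta\in S^{n-1}$ and $0\ne\eta\in\C^n$ with $\theta\cdot\eta=0$,
\begin{equation}\label{lines}
\text{the vectors }(\eta\cdot\partial_v)^jR(\theta),\quad j=0,1,2,\dots,\quad\text{span }\C^m.
\end{equation}
All dot products are bilinear. Condition \eqref{lines} says that the formal power series $R_i(\theta+z\eta)$ are linearly independent.

Fix a compact set $D\subset\bar\Omega_0$, the region where the medium is unknown. We call $\m$ \textit{non-degenerate} if for all $x\in D$ and $g'\in\mathcal P$, the $n+d+3$ functions of $\theta$
\begin{equation}\label{R}
R[u]=(1,\ u,\ \nabla_\theta u,\ P_0u,\dots,P_du)
\end{equation}
are independent on complex lines. The source is unknown everywhere.

\begin{theorem}\label{thm_main}
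Let $\m\in\mathcal M$ be non-degenerate, and let $\varphi$ be as in \eqref{convex}. Let $\tilde\m$ be any configuration with $(\tilde\lambda,\tilde\sigma,\tilde k)=(\lambda,\sigma,k)$ outside $D$.

(a) If $\tilde u=u$ on $\partial\Omega\times S^{n-1}$, then $(\tilde f,\tilde\sigma,\tilde k,\tilde\lambda)=(f,\sigma,k,\lambda)$. More generally, for any $a\in\R$, if $\tilde u=u$ over $\partial\Omega\cap\{\varphi>a\}$, then the same conclusion holds in $\{\varphi>a\}$.

(b) For any $N$ and any compact set of such $\tilde\m$, there are $C,\mu>0$ so that on that set,
\begin{equation}\label{stab}
\|(\tilde f,\tilde\sigma,\tilde k,\tilde\lambda)-(f,\sigma,k,\lambda)\|_{C^N}\le C\|\tilde u-u\|^\mu_{L^\infty(\partial\Omega\times S^{n-1})}.
\end{equation}
\end{theorem}

Note that $\tilde\m$ need not be close to $\m$, non-degenerate, or in $\mathcal M$. Also, $k$ determines $\sigma_s$, and it determines $g$ wherever $\sigma_s>0$.

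\begin{theorem}\label{thm_gen}
The non-degenerate configurations are open and dense in $\mathcal M$. Any $\m\in\mathcal M$ can be made non-degenerate by adding an arbitrarily small non-negative function to just one of the following:

(i) the source $f$, provided that $D\subset\Omega_0$;

(ii) the absorption $\sigma$, provided that $D\subset\Omega_0$ and $u>0$ over $\Omega_0$;

(iii) the illumination $h$, with no restriction on $D$.
\end{theorem}

\begin{remark}
Cases (i) and (ii) apply with $h=0$, and the known layer $\Omega_0\setminus D$ can be as thin as we please. Case (ii) covers localized markers. If $h=0$, $0\le f\not\equiv0$ and $\sigma_s>0$ in $\Omega_0$, then $u>0$ over $\Omega_0$. Indeed, $u\ge Qu$ shows that the set of $x\in\Omega_0$ with $u(x,\cdot)\not\equiv0$ is open and closed, and that $u>0$ over it. In case (iii) we can take $D=\bar\Omega_0$, and then nothing about the body is known in advance.
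\end{remark}

\begin{remark}
Some generic condition is necessary, for the same reason as in \cite{St}. Let $\Omega$, $\Omega_0$, $D$ be concentric balls, let $h=0$, and let $\m$ be radial with $\lambda,\sigma,\sigma_s$ supported in $D$. The outgoing radiation then depends only on the distance from the line to the center. By Abel inversion, it is also produced by a radial source in vacuum.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Both parts will follow from a statement about sequences. Let $\m_j$ be configurations with the same $(\lambda,\sigma,k)$ as $\m$ outside $D$, converging to a configuration $\m_\infty$. Then $u_j\to u_\infty$ in $C^\infty$. Assume that $w_j=u_j-u$ satisfies $|w_j|\le\eps_j$ over $\partial\Omega\cap\{\varphi>a\}$, where $0<\eps_j\to0$. Subtracting the equations, we get
\begin{equation}\label{diff}
\begin{gathered}
Tw_j=c_j(x)\cdot R^{(j)}(x,\theta),\\
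c_j=\big(f_j-f,\ \sigma-\sigma_j,\ \nabla(\lambda-\lambda_j),\ \sigma_{s,j}-\sigma_s,\ \sigma_{s,j}(g_j-g)\big),
\end{gathered}
\end{equation}
where $R^{(j)}=R[u_j]$ with $g'=g_j(x)$. Outside $D$, only the first component of $c_j$ can be non-zero, by \eqref{poly}.

Call $x\in\bar\Omega$ \textit{good} if $|w_j|+|c_j|=O(\eps_j^\mu)$ for some $\mu>0$, uniformly over a neighborhood of $x$ in $\bar\Omega$. Since $w_j$ and $c_j$ are bounded in $C^\infty$, interpolation shows that any $C^N$ norm, or the $L^2$ norm, can be used here instead. We claim that all points with $\varphi>a$ are good.

Let first $x\in\partial\Omega$, $\varphi(x)>a$. By strict convexity, every line through a point of $\bar\Omega$ near $x$ meets $\partial\Omega$ near $x$. Near $\partial\Omega$, we have $c_j=0$, and $w_j$ is constant along lines. Thus $x$ is good.

Suppose that the compact set $Z$ of points that are not good meets $\{\varphi>a\}$. Let $x_0$ maximize $\varphi$ on $Z$; then $x_0\in\Omega$. By \eqref{convex}, $\varphi$ has no local maximum in $\Omega$, so $x_0$ is a limit of good points. Hence $u_\infty(x_0,\cdot)=u(x_0,\cdot)$. If $x_0\in D$, it follows that $R^{(\infty)}(x_0,\cdot)$ is independent on complex lines. If $x_0\notin D$, we keep only the first component in \eqref{diff}, and the same is trivially true.

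We choose a weight $\psi$ with $\psi(x_0)=0$, $\d\psi(x_0)\ne0$, and a positive definite Hessian at $x_0$ in the metric $e^{2\lambda}\d x^2$, so that
\begin{equation}\label{below}
\psi<0\quad\text{on $Z\setminus\{x_0\}$, near $x_0$}.
\end{equation}
If $\d\varphi(x_0)\ne0$, take $\psi=e^{\beta(\varphi-\varphi(x_0))}-1-|x-x_0|^2$ with $\beta$ large. If $\d\varphi(x_0)=0$, then $x_0$ is a strict local minimum of $\varphi$. It is then isolated in $Z$, and \eqref{below} is void.

Let $\chi$ be a cutoff with small support, equal to $1$ near $x_0$. Apply Proposition~\ref{pr_C} below to $\chi w_j$, $\chi c_j$ and $R^{(\infty)}$. We have
\[
T(\chi w_j)-\chi c_j\cdot R^{(\infty)}=(\theta\cdot\nabla\chi)w_j+\chi c_j\cdot(R^{(j)}-R^{(\infty)}),
\]
and the last term is absorbed by the left-hand side of \eqref{carl} for large $j$. By \eqref{below}, there is $\alpha>0$ so that the compact set $\supp\d\chi\cap\{\psi\ge-2\alpha\}$ consists of good points. Therefore, for some $\mu>0$ and all large $\tau$,
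\[
\|e^{\tau\psi}\chi c_j\|+\|e^{\tau\psi}\chi w_j\|\le C\big(e^{-2\alpha\tau}+e^{C\tau}\eps_j^\mu\big).
\]
On a neighborhood of $x_0$ where $\chi=1$ and $\psi>-\alpha$, the $L^2$ norms of $c_j$ and $w_j$ are thus at most $C(e^{-\alpha\tau}+e^{(C+\alpha)\tau}\eps_j^\mu)$. Taking $\tau$ to be a small multiple of $\log(1/\eps_j)$, we see that $x_0$ is good. This contradiction proves the claim.

For (a), take $\m_j=\tilde\m$ and $\eps_j=1/j$. Then $f$, $\sigma$, $k$ and $\nabla\lambda$ agree with their counterparts in $\{\varphi>a\}$. Each component of that set reaches $\partial\Omega$, because $\varphi$ has no interior local maximum. Hence $\tilde\lambda=\lambda$ there too.

If (b) fails, there are $\m_j$ in the compact set for which the left-hand side of \eqref{stab} exceeds $j\eps_j^{1/j}$, where $\eps_j$ is the norm on the right. Then $\eps_j>0$ by (a), and $\eps_j\to0$ since the left-hand side is bounded. Pass to a convergent subsequence and take $a<\min\varphi$. All points are good, so the left-hand side is $O(\eps_j^\mu)$ for some $\mu>0$, a contradiction.
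\end{proof}

For Theorem~\ref{thm_gen}, we show that a failure of \eqref{lines} imposes infinitely many independent conditions. Fix $x\in D$, $g'$, $\theta$ and $\eta$. Let $\mathcal A$ be the space of sums of a distribution supported at $\theta$ and a real analytic function on $S^{n-1}$.

\begin{lemma}\label{lem_rank}
Let $\mathcal D=a_1+a'\cdot\nabla_\theta+\sum_{i=0}^d a_i''P_i$, with complex coefficients not all zero. Then the distributions $\Lambda_j(U)=(\eta\cdot\partial_v)^j(\mathcal DU)(\theta)$, $j\ge0$, span an infinite dimensional subspace of $\mathcal A$.
\end{lemma}

\begin{proof}
Let $a''\ne0$, and put $\Pi=\sum a_i''p_i$. With $t=\theta\cdot\theta'$ and $y=\eta\cdot\theta'$, the analytic part of $\Lambda_j$ is the function
\[
\theta'\longmapsto\partial_z^j\,\Pi\big((t+zy)(1+z^2\eta\cdot\eta)^{-1/2}\big)\big|_{z=0}.
\]
It is a polynomial in $y$ with leading term $\Pi^{(j)}(t)y^j$, and $\Pi^{(j)}\not\equiv0$ by \eqref{poly}. Since $n\ge3$, $y$ takes infinitely many values for each fixed $t\in(-1,1)$. These functions are therefore linearly independent.

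Let $a''=0$. Choose a real $e\perp\theta$ with $e\cdot\eta\ne0$, and with $(a'\cdot e,a'\cdot\theta)\ne0$ if $a'\ne0$. Take $U=(e\cdot v/\theta\cdot v)^N$ near $\theta$. Along $v=\theta+z\eta$,
\[
\mathcal DU=(z\,e\cdot\eta)^{N-1}\Big[a_1z\,e\cdot\eta+N(v\cdot v)^{1/2}\big(a'\cdot e-z(e\cdot\eta)(a'\cdot\theta)\big)\Big].
\]
For large $N$, this vanishes at $z=0$ to order exactly $N-1$ or $N$. The map $U\mapsto(\Lambda_jU)_j$ thus has infinite rank.
\end{proof}

Let $\dot u$ be the derivative of $u$ in the direction of a perturbation $\delta$ of $f$, $\sigma$ or $h$. In cases (i) and (ii), $\delta\in C_0^\infty(\Omega_0)$ and $\dot u=T^{-1}(\beta\delta)$, where $\beta=1$ or $\beta=-u$ has no zeros over $\Omega_0$. In case (iii), $T\dot u=0$ and $\dot u=\delta$ on $\partial_-S\Omega$. In all cases, with $\dot u_b$ the ballistic part,
\[
\dot u-\dot u_b=T^{-1}K\dot u_b=\sum_{j\ge1}Q^j\dot u_b.
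\]

\begin{lemma}\label{lem_pert}
In each of the three cases, for any $0\ne\Lambda\in\mathcal A$ there is $\delta$ with $\Lambda(\dot u(x,\cdot))\ne0$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda^0+\rho$, with $\Lambda^0$ supported at $\theta$ and $\rho$ analytic. We construct perturbations $\delta_r$ for which $\Lambda(\dot u(x,\cdot))$ has a non-zero limit as $r\to0$.

Suppose first that $\Lambda^0\ne0$ has order $\ell$. Use coordinates $z\in\R^{n-1}$ on the sphere, centered at $\theta$. Choose $a\in C_0^\infty(\R^{n-1})$ not annihilated by the top order part of $\Lambda^0$. In cases (i) and (ii), set
\[
\delta_r(\gamma_{x,z}(t))=r^\ell a(z/r)\chi(t).
\]
Here $0\le\chi\not\equiv0$ is supported in a short interval of small negative times, chosen to avoid the finitely many self-intersections of $\gamma_{x,\theta}$. In case (iii), the map from $z$ to the incoming line of $\gamma_{x,z}$ is an immersion. Complete $z$ to coordinates $(z,z')$ on the manifold of lines, and set $\delta_r=r^\ell a(z/r)\chi(z'/r)$, with $\chi\in C_0^\infty$, $\chi(0)=1$.

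In all cases, $\dot u_b(x,z)=r^\ell a(z/r)e(z)$ near $z=0$, with $e$ smooth and $e(0)\ne0$. Thus $\Lambda^0(\dot u_b(x,\cdot))$ has a non-zero limit. Next, $\delta_r$ is bounded in $C^\ell$, and
\[
\sup_y\int_{S^{n-1}}|\partial_y^\alpha\dot u_b(y,\theta')|\,\d\theta'\to0,\qquad|\alpha|\le\ell.
\]
In cases (i) and (ii), this follows from Lemma~\ref{lem_Q}(a). In case (iii), it holds because the directions in $\supp\dot u_b$ lie within $O(r)$ of the curve $\dot\gamma_{x,\theta}$ in $S^{n-1}$. Hence $\rho(\dot u_b(x,\cdot))\to0$, and $K\dot u_b\to0$ in $C^\ell$. By Theorem~\ref{thm_direct}(b), $\dot u-\dot u_b\to0$ in $C^\ell$, which settles this case.

Suppose now that $\Lambda^0=0$. If $T_0\varphi(x,\theta_0)=0$, then $\varphi\circ\gamma_{x,\theta_0}$ has a strict global minimum at $t=0$, by \eqref{convex}. So there is a neighborhood $V$ of $\theta_0$, disjoint from $-V$, so that the rays with directions in $\pm V$ pass through $x$ only once. By analyticity, $\rho\not\equiv0$ on $V$. Let $0\le a\in C_0^\infty(V)$, $a\not\equiv0$, be concentrated near a point where $\rho\ne0$. In cases (i) and (ii), set
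\[
\delta_r(\gamma_{x,\theta'}(t))=r^{-1}a(\theta')\chi(t/r),\qquad\chi\in C_0^\infty((-2,-1)),\quad\int\chi=1.
\]
In case (iii), let $\delta_r$ be uniformly bounded and equal to $a(\theta')$ on the incoming line of $\gamma_{x,\theta'}$ for $\theta'\in V$, with supports shrinking to the lines with $\theta'\in\supp a$.

Then $\dot u_b$ is uniformly bounded, since a ray has length $O(r)$ in a ball of radius $2r$. Moreover, $\dot u_b(x,\cdot)\to ae$ pointwise, with $e$ continuous and non-vanishing. A ray that visits $x$ twice contributes nothing to that limit, because its directions at $x$ are not in $\pm V$. On the other hand, $\dot u_b\to0$ on each ray that misses $x$, hence in $L^1$. By Lemma~\ref{lem_Q}(a), if $F_r$ is uniformly bounded and tends to $0$ in $L^1$, then $\sup_y\int|QF_r(y,\theta')|\,\d\theta'\to0$. Applying this to each term of the series for $\dot u-\dot u_b$, which converges geometrically in $L^\infty$, we get $\Lambda(\dot u(x,\cdot))\to\int\rho ae\ne0$.
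\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_gen}]
Let $\pi=(x,g',\theta,\eta,a)$, where $x\in D$, and $\eta$ and $a\in\C^{n+d+3}$ are unit vectors with $\theta\cdot\eta=0$. These parameters form a compact subset of a manifold of some dimension $\nu$. A configuration is degenerate exactly when for some $\pi$, all the numbers
\[
F_j=(\eta\cdot\partial_v)^j(a\cdot R[u])(x,\theta),\qquad j\ge0,
\]
vanish. By compactness, finitely many $F_j$ witness the non-degeneracy of a given $\m$. Openness then follows from Theorem~\ref{thm_direct}(a).

To prove the rest, fix $\m$ and $\pi_0$. If only the first component of $a$ is non-zero, then $F_0\ne0$ for $\pi$ near $\pi_0$ and all small perturbations. Otherwise, the derivative of $F_j$ in the direction $\delta$ is $\Lambda_j(\dot u(x,\cdot))$. By Lemmas~\ref{lem_rank} and~\ref{lem_pert}, these functionals of $\delta$ span an infinite dimensional space. We can therefore select $\nu+1$ of the real and imaginary parts of the $F_j$ whose derivatives are independent on the span of finitely many perturbations. Those perturbations can be taken non-negative, since each one is a difference of two non-negative ones. The independence persists for $\pi$ near $\pi_0$.

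Cover the parameter set by finitely many such neighborhoods, and let $\delta_1,\dots,\delta_M$ be all the perturbations used. Perturb $\m$ by $\sum y_i\delta_i$, with $y\in\R^M$ small. Each $F_j$ is smooth in $(\pi,y)$ near $y=0$. In case (ii), this follows from Theorem~\ref{thm_direct}(b) and a Neumann series. Over each neighborhood, the common zeros of the $F_j$ lie in a manifold of dimension $\nu+M-(\nu+1)<M$. Their projection to the $y$ space has measure zero. Thus there are arbitrarily small $y$, with all $y_i>0$, that give a non-degenerate configuration.
\end{proof}

\section{A Carleman Estimate}\label{sec_4}

It remains to prove the estimate behind Theorem~\ref{thm_main}. Below, $\|\cdot\|$ is the $L^2$ norm, and $\|F\|_N^2=\int\|F(x,\cdot)\|^2_{H^N(S^{n-1})}\,\d x$. No derivatives in $x$ appear in the latter norm.

\begin{proposition}\label{pr_C}
Let $x_0\in\Omega$. Let $\psi$ be smooth, with $\d\psi(x_0)\ne0$ and with a positive definite Hessian at $x_0$ in the metric $e^{2\lambda}\d x^2$. Let $R(x,\theta)$ be smooth and $\R^m$-valued, with $R(x_0,\cdot)$ independent on complex lines. Then there are a neighborhood $U$ of $x_0$ and constants $N$, $C$ so that
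\begin{equation}\label{carl}
\|e^{\tau\psi}c\|+\tau^{1/2}\|e^{\tau\psi}w\|\le C\|e^{\tau\psi}(Tw-c\cdot R)\|_N
\end{equation}
for all large $\tau$, all $c\in C_0^\infty(U;\R^m)$, and all $w\in C_0^\infty(U\times S^{n-1})$.
\end{proposition}

\begin{proof}
We begin with some reductions. Along a unit speed geodesic, with $W=e^{\tau\psi}w$,
\[
\int|W'-\tau\psi'W|^2\,\d t=\int\big(|W'|^2+\tau^2|\psi'W|^2+\tau\psi''|W|^2\big)\,\d t.
\]
Integrating over all geodesics, we get $\tau^{1/2}\|e^{\tau\psi}w\|\le C\|e^{\tau\psi}T_0w\|$ for small $U$. Next, $E=\exp\int_{-L}^0\sigma(\gamma_{x,\theta}(t))\,\d t$ satisfies
\[
T_0(Ew)-c\cdot ER=E(Tw-c\cdot R)+EKw,\qquad\|e^{\tau\psi}EKw\|_N\le C\|e^{\tau\psi}w\|.
\]
The last term can be absorbed for large $\tau$, and $ER$ is still independent on complex lines at $x_0$. So it is enough to prove, for any $R$ as in the proposition, that
\begin{equation}\label{goal}
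\|e^{\tau\psi}c\|\le C\|e^{\tau\psi}(T_0w-c\cdot R)\|_N.
\end{equation}

Extend $w$ and $R$ to non-zero tangent vectors $v$ as homogeneous functions of degrees $0$ and $1$. The extension of degree $1$ of $T_0w$ is $Gw$, where $G=v\cdot\partial_x-\Gamma(v,v)\cdot\partial_v$ generates the geodesic flow $\Phi_t(x,v)=(\gamma(t),\dot\gamma(t))$. From here on, geodesics have their affine parameter. Homogeneity gives the identity of formal series
\[
R\big(v+z(\eta+\alpha v)\big)=(1+\alpha z)R\big(v+z(1+\alpha z)^{-1}\eta\big).
\]
Hence \eqref{lines} holds at $x_0$ for every real $v\ne0$ and every complex $\eta$ that is not a multiple of $v$. In this form it does not depend on the coordinates.

Choose coordinates $x=(x',x_n)$ in which $x_0=0$, $\psi-\psi(x_0)=x_n$, and the Hessian of $\psi$ at $0$ equals $|v'|^2$ on $\{v_n=0\}$. Let $U=\{|x|<\rho\}$ and $\eps=\tau^{-1/2}\le\rho\le1$. As in \cite{V}, we use the initial velocities
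\begin{equation}\label{vel}
v=(\omega,\eps q),\qquad\omega\in S^{n-2},\quad q\in\R.
\end{equation}

Let $\mathcal S$ be the Schwartz space in $(s,\omega,q)\in\R\times S^{n-2}\times\R$. For $b\in\mathcal S$, possibly depending on $x$ as well, set
\begin{align*}
\hat b(\xi)&=\int e^{is(\omega\cdot\xi'+q\xi_n)}\,b\,\d s\,\d\omega\,\d q,\\
\Op(b)F(x)&=\int b\,F(x'+\eps s\omega,\,x_n+\eps^2sq)\,\d s\,\d\omega\,\d q.
\end{align*}
If $b$ is independent of $x$, then $\Op(b)$ is the Fourier multiplier $\hat b(\xi_\eps)$, where $\xi_\eps=(\eps\xi',\eps^2\xi_n)$. Put $\zeta=\xi+i\tau e_n$, so that $e^{\tau x_n}\partial_xe^{-\tau x_n}$ has symbol $i\zeta$. With $\jb\xi=(1+|\xi|^2)^{1/2}$, we have
\begin{equation}\label{zeta}
\eps^{-2}\le|\zeta|\le\eps^{-2}\jb{\xi_\eps}.
\end{equation}
We use the norms $|F|_{j,l}=\big\|\jb{\xi_\eps}^j|\zeta|^{-l}\hat F\big\|$.

\begin{lemma}\label{lem_op}
Let $j,l\ge0$ be integers.

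(a) For $b\in\mathcal S$, or $b\in C_0^\infty(\R^n_x;\mathcal S)$, we have $|\Op(s^jb)F|_{1,l}\le C|F|_{-j,l}$, where $C$ is a continuous seminorm of $b$ independent of $\eps$.

(b) For $\chi\in C_0^\infty(\R^n)$, multiplication by $\chi(x/\rho)$ is bounded in $|\cdot|_{1,l}$, uniformly in $\eps\le\rho\le1$.
\end{lemma}

\begin{proof}
We show first that $|\hat b(\xi)|\le C\jb\xi^{-1}$. Integration in $s$ gives
\[
|\hat b(\xi)|\le C\int\jb q^{-3}\jb{\omega\cdot\xi'+q\xi_n}^{-2}\,\d\omega\,\d q.
\]
Integrating in $q$, we get the bound $C\jb{\xi_n}^{-1}$. To get $C|\xi'|^{-1}$, note that on $\{|\omega\cdot\xi'|\le|\xi'|/2\}$, the variable $\omega\cdot\xi'$ has density at most $C/|\xi'|$, and integrate in $\omega$. On the complement, either $|\omega\cdot\xi'+q\xi_n|\ge|\xi'|/4$, which is enough, or $|q\xi_n|\ge|\xi'|/4$. In the latter case, use $\jb q^{-1}\le4|\xi_n|/|\xi'|$ and integrate in $q$.

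The phase $\Theta=s(\omega\cdot\xi'+q\xi_n)$ satisfies
\[
s\xi_n=\partial_q\Theta,\qquad s\xi'=\big(\nabla_\omega+\omega(s\partial_s-q\partial_q)\big)\Theta.
\]
Integrating by parts $j$ times, we obtain $|\widehat{s^jb}(\xi)|\le C\jb\xi^{-1-j}$. This proves (a) for $b$ independent of $x$. By Peetre's inequality and $|\zeta|\ge\eps^{-2}$, multiplication by $e^{ix\cdot\kappa}$ has norm at most $C\jb{\eps\kappa}^{1+l}$ in $|\cdot|_{1,l}$. Fourier inversion in $x$ now gives the rest of (a), and (b).
\end{proof}

\begin{lemma}\label{lem_ray}
There is $t_0>0$ with the following property. Let $\vartheta\in C_0^\infty(S^{n-2}\times\R)$, let $e(x,t,v)$ be smooth and supported in $|x|,|t|\le t_0$, and let $a\ge0$ be an integer. Then for small $\eps$, with $v$ as in \eqref{vel} and $\gamma=\gamma_{x,v}$,
\[
\eps^{-1}\int\vartheta(\omega,q)\,t^ae(x,t,v)\,e^{\tau(x_n-\gamma_n(t))}F(\gamma(t))\,\d t\,\d\omega\,\d q=\eps^a\Op(s^ab_\eps)F(x).
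\]
The family $b_\eps$ is bounded in $C_0^\infty(\R^n;\mathcal S)$, each seminorm being controlled by finitely many derivatives of $e$. If $a=0$, then as $\eps\to0$,
\[
b_\eps|_{x=0}\to e^{-sq}\,\vartheta(\omega,q-s/2)\,e(0,0,(\omega,0))\quad\text{in $\mathcal S$}.
\]
\end{lemma}

\begin{proof}
For $v=(\omega,y)$, write $\gamma(t)-x=\tilde t\,(\tilde\omega,\tilde y)$, where $\tilde\omega\in S^{n-2}$ and $\tilde t$ has the sign of $t$. The map $(t,\omega,y)\mapsto(\tilde t,\tilde\omega,\tilde y)$ is smooth. At $t=0$ it is the identity, and $\partial_t\tilde t=1$. For small $x,t,y$, it is therefore a diffeomorphism, with Jacobian $1$ at $t=0$ and with inverse
\[
t=\tilde t+\tilde t^2B_1,\qquad\omega=\tilde\omega+\tilde tB_2,\qquad y=\tilde y+\tilde tB_3,
\]
where the $B_i$ are smooth in $(x,\tilde t,\tilde\omega,\tilde y)$. Since $\ddot\gamma_n$ is the Hessian of $\psi$ evaluated on $\dot\gamma$, we have $B_3=-1/2$ for $x=\tilde t=\tilde y=0$. Fix $t_0$ so small that $B_3\le-1/4$ on the support of the integrand for small $\eps$.

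Substitute $y=\eps q$, $\tilde t=\eps s$, $\tilde y=\eps\tilde q$. The integral takes the stated form, with $b_\eps$ equal to
\[
e^{-s\tilde q}\,\vartheta(\tilde\omega+\eps sB_2,\ \tilde q+sB_3)
\]
times a smooth function of $(x,\eps s,\tilde\omega,\eps\tilde q)$. On the support, $\tilde q+sB_3$ is bounded. Hence $|\tilde q|\le C\jb s$ and $s\tilde q\ge s^2/4-C|s|$ there. Differentiation produces only polynomial factors, so $b_\eps$ is bounded as claimed. The limit holds pointwise, and therefore in $\mathcal S$.
\end{proof}

We now bring in John's operators. Let $H_i=\partial_{x_i}-\Gamma^k_{il}v^l\partial_{v_k}$ be the horizontal derivatives, and set
\[
L_{ij}=H_i\partial_{v_j}-H_j\partial_{v_i},\qquad L^\flat_{ij}=\partial_{x_i}\partial_{v_j}-\partial_{x_j}\partial_{v_i}.
\]
Let $\LL$ be a product of $l\ge0$ operators $L_{ij}$, and let $\LL^\flat$ be the corresponding product of the $L^\flat_{ij}$.

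\begin{lemma}\label{lem_john}
We have $\LL(F\circ\Phi_t)=(\LL^tF)\circ\Phi_t$, where $\LL^t-\LL^\flat$ is a finite sum of terms $t^ae(t,x,v)\partial_x^\alpha\partial_v^\beta$ with $e$ smooth. In each term, either $|\alpha|<l$, or $|\alpha|=l+j$ with $j\ge0$ and $a\ge\max(3j,1)$.
\end{lemma}

\begin{proof}
Take $\LL=L_{ij}$ first. The push-forwards of $H_i$ and $\partial_{v_i}$ under $\Phi_t$ have as $x$ components the Jacobi fields with initial data $(e_i,0)$ and $(0,e_i)$. If $e_i(t)$ is the parallel translate of $e_i$, those fields are $e_i(t)+O(t^2)$ and $te_i(t)+O(t^3)$. The part of $L_{ij}^t$ of second order in $\partial_x$ therefore has symbol, up to sign,
\[
t(\xi\cdot e_i(t))(\xi\cdot e_j(t))-t(\xi\cdot e_j(t))(\xi\cdot e_i(t))+O(t^3)=O(t^3).
\]
Since $L^0_{ij}=L_{ij}$, the difference $L^t_{ij}-L^\flat_{ij}$ consists of three kinds of terms: $t^3$ times operators of order two in $\partial_x$; $t$ times operators of order one in $\partial_x$; and operators without $\partial_x$.

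In a product of $l$ factors, let these kinds occur $n_1$, $n_2$, $n_3$ times, not all zero. The resulting terms have $a=3n_1+n_2$ and $|\alpha|\le l+n_1-n_3$, which proves the lemma.
\end{proof}

Fix $\chi\in C_0^\infty(|x|<3)$ equal to $1$ for $|x|\le2$, and $\chi_0\in C_0^\infty(-1,1)$ equal to $1$ on $[-1/2,1/2]$. For $F(x,v)$ smooth, homogeneous in $v$ and supported over $U$, define, with $v$ as in \eqref{vel},
\[
\mathcal BF(x)=\chi(x/\rho)\,e^{\tau x_n}\eps^{-1}\int\vartheta(\omega,q)\chi_0(t/t_0)\,[\LL(F\circ\Phi_t)](x,v)\,\d t\,\d\omega\,\d q.
\]
If $\rho$ is small, then $\int\chi_0(t/t_0)(Gw)\circ\Phi_t\,\d t=0$ for $|x|\le3\rho$ and $|v|$ near $1$, because the geodesic is outside $U$ when $t_0/2\le|t|\le t_0$. Hence
\begin{equation}\label{kill}
\mathcal BGw=0.
\end{equation}

We estimate $\mathcal B$ first on $F=F_0(x)Y(v)$. By Lemmas~\ref{lem_op} and~\ref{lem_ray} and by \eqref{zeta}, a term $t^ae\,\partial_x^\alpha\partial_v^\beta$ of $\LL^t$ contributes to $|\mathcal BF|_{1,l}$ at most
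\[
C\eps^{a-2j}\|e^{\tau x_n}F_0\|\quad\text{if }|\alpha|=l+j,\ a\ge j\ge0,\qquad C\eps^2\|e^{\tau x_n}F_0\|\quad\text{if }|\alpha|<l.
\]
The constant is controlled by finitely many derivatives of $Y$. By Lemma~\ref{lem_john}, the contribution of $\LL^\flat$ is thus $O(1)$, and \emph{all other contributions are $O(\eps)$}. A general $F$ can be cut off to a compact set of velocities and expanded in a Fourier series in $v$. This gives
\begin{equation}\label{Bbound}
|\mathcal BF|_{1,l}\le C\|e^{\tau x_n}F\|_N,
\end{equation}
where $N$ depends on $l$ and $n$ only, and $C$ depends on $\vartheta$ but not on $\rho$ or $\eps$.

Next we compute $\mathcal B(c\cdot R^0)$, where $R^0(v)=R(0,v)$. Following \cite{UV}, we use a truncated Gaussian,
\[
\vartheta(\omega,q)=Y(\omega)e^{-q^2}\chi_0(q/M),\qquad Y\in C^\infty(S^{n-2}).
\]
Put $\tilde c=e^{\tau x_n}c$ and write $\LL^\flat=\sum_{|\alpha|=l}\partial_x^\alpha\LL_\alpha(\partial_v)$. Errors below are measured in $|\cdot|_{1,l}$, relative to $\|\tilde c\|$. Up to $O(\eps)$,
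\[
\mathcal B(c\cdot R^0)=\chi(x/\rho)\sum_{|\alpha|=l}\Op(b^\alpha_\eps)\cdot(\partial_x-\tau e_n)^\alpha\tilde c,
\]
with vector valued $b_\eps^\alpha$. By Lemma~\ref{lem_ray}, $b_\eps^\alpha|_{x=0}$ converges in $\mathcal S$ to
\[
b^\alpha_0=Y(\omega)\,(\LL_\alpha R^0)(\omega,0)\,e^{-q^2-s^2/4}\,\chi_0\big((q-s/2)/M\big).
\]
We simplify this in three steps, each justified by Lemma~\ref{lem_op}.

First, we freeze $b^\alpha_\eps$ at $x=0$. The error is at most $C_M\rho$, since multiplication by $x_i\chi(x/\rho)$ has norm $O(\rho)$. Second, we replace the frozen amplitude by $b_0^\alpha\chi_0(\eps^{1/2}s)\chi_0(\eps^{1/2}q)$. The resulting operator moves supports by less than $\rho$ when $\eps$ is small, so the factor $\chi(x/\rho)$ can be dropped. We then remove those two cutoffs again. The errors in this step tend to $0$ with $\eps$. Third, we replace $\chi_0((q-s/2)/M)$ by $1$. The error is at most some $\kappa_M$, independent of $\rho$ and $\eps$, with $\kappa_M\to0$ as $M\to\infty$.

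What remains is a Fourier multiplier, computed from
\[
\int e^{is(\omega\cdot\xi'+q\xi_n)}e^{-q^2-s^2/4}\,\d q\,\d s=\frac{2\pi}{\jb{\xi_n}}\exp\Big(-\frac{(\omega\cdot\xi')^2}{\jb{\xi_n}^2}\Big)=:\varrho(\omega,\xi).
\]
Let $\LL(\nu,\partial_v)$ be $\LL^\flat$ with $\partial_x$ replaced by $\nu\in\C^n$. Let $A(\xi)$ be the Fourier transform of $\tilde c$, and set
\[
Z_\LL(\omega,\xi)=A(\xi)\cdot\big(\LL(\zeta/|\zeta|,\partial_v)R^0\big)(\omega,0).
\]
By \eqref{kill}, $\mathcal B(c\cdot R^0)=-\mathcal B(Gw-c\cdot R)-\mathcal B(c\cdot(R-R^0))$, and $R-R^0=O(\rho)$ on $U$ together with its $v$ derivatives. So \eqref{Bbound} yields
\begin{multline}\label{mult}
\Big\|\jb{\xi_\eps}\int Y(\omega)Z_\LL(\omega,\xi)\varrho(\omega,\xi_\eps)\,\d\omega\Big\|\\
\le C_M\|e^{\tau x_n}(Gw-c\cdot R)\|_N+\big(\kappa_M+C_M\rho+o(1)\big)\|\tilde c\|,
\end{multline}
where $o(1)$ refers to $\eps\to0$ with $M$ and $\rho$ fixed.

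It remains to bound the left-hand side from below, and here $n\ge3$ is used twice. For a unit vector $\nu\in\C^n$, the vectors $\nu_ie_j-\nu_je_i$ span a space of dimension $n-1\ge2$. That space contains some $\eta$ which is not a multiple of $(\omega,0)$. Each power $(\eta\cdot\partial_v)^l$ is a combination of the operators $\LL(\nu,\partial_v)$. By \eqref{lines}, the vectors $(\LL(\nu,\partial_v)R^0)(\omega,0)$ therefore span $\C^m$. By compactness in $(\nu,\omega)$, there are $l_0$ and $c_0>0$ so that
\[
\sum_{\LL}|Z_\LL(\omega,\xi)|^2\ge c_0|A(\xi)|^2\quad\text{for all }\omega,\xi,\tau,
\]
where the sum is over the products of length $l\le l_0$. Also, the set $\{\omega\in S^{n-2};\ |\omega\cdot\xi'|\le\jb{\xi_n}\}$ has measure at least a constant times $\min(1,\jb{\xi_n}/|\xi'|)$. Hence $\jb\xi\int\varrho(\omega,\xi)\,\d\omega\ge c_1>0$.

Let $Y$ run over the finitely many functions $\partial_v^\beta R^0_i(\omega,0)$, $|\beta|\le l_0$. As a function of $\omega$, the complex conjugate of $Z_\LL$ is a combination of those $Y$, with coefficients bounded by $C|A(\xi)|$. Therefore,
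\[
c_0c_1|A|^2\le\jb{\xi_\eps}\sum_\LL\int|Z_\LL|^2\varrho(\omega,\xi_\eps)\,\d\omega\le C|A|\sum_{\LL,Y}\jb{\xi_\eps}\Big|\int YZ_\LL\,\varrho(\omega,\xi_\eps)\,\d\omega\Big|.
\]
Divide by $|A|$, take the $L^2$ norm in $\xi$, and apply \eqref{mult} to each term. We get
\[
\|\tilde c\|\le CC_M\|e^{\tau x_n}(Gw-c\cdot R)\|_N+C\big(\kappa_M+C_M\rho+o(1)\big)\|\tilde c\|,
\]
with $C$ independent of $M$, $\rho$ and $\eps$. Choose $M$ large, then $\rho$ small, and then $\eps$ small. The last term is absorbed, which proves \eqref{goal} and the proposition.
\end{proof}

\end{document}
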